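# Bose–Einstein Condensation in a Trapped Gas at Positive Temperature beyond the Gross–Pitaevskii Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ bosons with a repulsive finite-range interaction, hard spheres included, in a harmonic trap of frequency $\omega$ at temperatures of the order of the critical one. Deuchert, Seiringer and Yngvason determined the free energy and the one-particle density matrix of this system for scattering lengths $a_N\lesssim\omega^{-1/2}N^{-1}$. We extend their free energy formula to all $a_N\ll\omega^{-1/2}N^{-1/6}$, that is, to all scattering lengths much smaller than the thermal wavelength.

Under the same condition, strengthened by a power of $\ln N$, we prove their trace norm asymptotics for the one-particle density matrix of the Gibbs state. In particular, the gas condenses into the Gross–Pitaevskii minimizer, with the transition temperature and the condensate fraction of the ideal gas to leading order. The exponent $1/6$ is optimal for these asymptotics.

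**Contents.** 1. Introduction and main results. 2. Proof of the upper bound. 3. Proof of the lower bound. 4. Proof of the local bounds. 5. Proof of the asymptotics of the one-particle density matrix. A. Some properties of the ideal Bose gas.

## 1 Introduction and main results

### 1.1 Background and summary

Bose–Einstein condensation (BEC) in traps is well understood in the Gross–Pitaevskii (GP) limit, where the scattering length is of order $1/N$ in units of the oscillator length. The ground state energy was found in [LSY], condensation was proved in [LS], and optimal rates were obtained in [NNRT, BSS]. Deuchert, Seiringer and Yngvason [DSY] treated temperatures comparable to the critical one. They showed that the system consists of an ideal thermal cloud and a GP condensate, and in their Remark 7 they named BEC beyond the GP limit as an open problem. Later work at such temperatures covers the homogeneous GP limit [DS1] and traps with mean-field interactions [DS2].

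Most results beyond the GP limit concern homogeneous gases at zero or very low temperature. Energy estimates give BEC in boxes whose size is a limited inverse power of the gas parameter [ABS, F, CLN, J]. Trapped ground states with soft interactions in a Thomas–Fermi regime are studied in [DG]. Recent preprints of OpenAI [O1, O2, O3] obtain a positive condensate fraction for the homogeneous gas in the thermodynamic limit, and [O4] obtains the depletion of the ground state. The temperatures allowed there lie far below the interaction energy per particle, and these results do not locate the transition.

Here we treat the trapped gas at temperatures of the order of the critical one. The GP coupling constant, which is bounded in [DSY], may grow like $N^{5/6}$ up to logarithms. In this whole range we determine the condensate fraction, the condensate wavefunction and the thermal cloud.

### 1.2 Notation

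The relation $A\lesssim B$ stands for $A\le CB$ with $C$ independent of $N$, and $A\sim B$ for $A\lesssim B\lesssim A$. We put $\lambda=\ln N$ and write $A\preceq B$ if $A\lesssim\lambda^qB$ with a universal exponent $q$. A quantity is *negligible* if it is $O(N^{-q})$ for every $q$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

We set $p_t(x)=(4\pi t)^{-3/2}e^{-x^2/4t}$. The Brownian bridge measure from $x$ to $y$ in time $t$, with total mass $p_t(x-y)$, is denoted by $W^t_{x,y}$.

### 1.3 The model

Let $v:\mathbb R^3\to[0,\infty]$ be radial and measurable, vanish for $|x|>r_0$, and have scattering length one. Then $v_N(x)=a_N^{-2}v(x/a_N)$ has scattering length $a_N$. With $V(x)=\omega^2x^2/4$, the Hamiltonian is

$$H_N=\sum_{i=1}^N\big(-\Delta_i+V(x_i)-\tfrac32\omega\big)+\sum_{i<j}v_N(x_i-x_j),$$

defined as a quadratic form on symmetric functions. Its free energy is $F=-\beta^{-1}\ln\operatorname{Tr}e^{-\beta H_N}$. The one-particle density matrix of its Gibbs state is $\gamma_N$, with $\operatorname{Tr}\gamma_N=N$.

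For the canonical ideal gas these objects are called $F_0$ and $\gamma_{N,0}$. We write $\varphi_0$ for the oscillator ground state and $N_0=\langle\varphi_0,\gamma_{N,0}\varphi_0\rangle$. Finally,

$$E^{\rm GP}=\min_{\|\phi\|_2^2=N_0}\int\Big(|\nabla\phi|^2+(V-\tfrac32\omega)|\phi|^2+4\pi a_N|\phi|^4\Big),$$

and $\phi^{\rm GP}$ is the positive minimizer.

### 1.4 Length scales and heuristics

We take $N\to\infty$ with $N(\beta\omega)^3\sim1$. The ideal gas condenses below $T_c=\omega(N/\zeta(3))^{1/3}$, and its thermal cloud has radius of order $\omega^{-1}\beta^{-1/2}$. The GP coupling constant is

$$g_N=Na_N\omega^{1/2}.$$

For large $g_N$ the GP minimizer has radius of order $\omega^{-1/2}g_N^{1/5}$ and energy per particle of order $\omega g_N^{2/5}$. The ratio of the two radii is of order $(a_N\beta^{-1/2})^{1/5}$. One therefore expects the condensate and the cloud to separate as long as $a_N\ll\beta^{1/2}$, which means $g_N\ll N^{5/6}$.

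### 1.5 The main theorem

**Theorem 1.1.** *There is a universal $q_0>0$ with the following property. Let $v$ be as above, and let $N\to\infty$ with $N(\beta\omega)^3\sim1$.*

*(a) If $a_N\beta^{-1/2}\to0$, then*

$$\lim\frac{|F-F_0-E^{\rm GP}|}{\omega N(1+g_N)^{2/5}}=0.\tag{1.1}$$

*(b) If $a_N\beta^{-1/2}\le(\ln N)^{-q_0}$, then in trace norm*

$$\lim\frac1N\Big\|\gamma_N-\Big(\gamma_{N,0}-N_0|\varphi_0\rangle\langle\varphi_0|+|\phi^{\rm GP}\rangle\langle\phi^{\rm GP}|\Big)\Big\|_1=0,\tag{1.2}$$

*and in operator norm*

$$\lim\frac1N\big\|\gamma_N-|\phi^{\rm GP}\rangle\langle\phi^{\rm GP}|\big\|=0.\tag{1.3}$$

*In particular, the largest eigenvalue of $\gamma_N$ is $N[1-(\beta T_c)^{-3}]_++o(N)$, and all others are $o(N)$.*

### 1.6 Remarks

**1.** For bounded $g_N$ the statement is contained in [DSY, Theorem 1.1 and Remark 2]. Theorem 1.1 allows $g_N=N^\kappa$ for every $\kappa<5/6$.

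**2.** The exponent $5/6$ in (b) cannot be increased. Suppose that $a_N\beta^{-1/2}\to\infty$. Then the ball of radius $\omega^{-1}\beta^{-1/2}$ can hold only $o(N)$ hard spheres, while the ideal thermal cloud puts a positive fraction of all particles there. Hence (1.2) fails.

**3.** In [DSY], (1.2) is proved for all states with free energy $F+o(\omega N)$. Below $T_c$ this becomes false once $g_N\to\infty$. Indeed, conjugate the Gibbs state by $\prod_je^{ik\cdot x_j}$, where $1/|k|$ is the condensate radius. This costs $Nk^2\sim\omega Ng_N^{-2/5}$, and it changes the condensate to $e^{ik\cdot x}\phi^{\rm GP}$. So (b) does not follow from (a).

**4.** Unlike [DSY], we assume that $v$ has finite range. We have not tried to optimize $q_0$, and the case of fixed $a_N\beta^{-1/2}>0$ is not covered.

### 1.7 Supplementary 1: Units and Thomas–Fermi theory

By Remark 1 and a subsequence argument, we may assume that $g_N\to\infty$ and that $N(\beta\omega)^3$ converges. We scale to $\beta=1$ and set

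$$a=a_N,\qquad \xi=a^{-1/5},\qquad R=(\omega\xi)^{-1}.$$

These parameters satisfy

$$1\ll\xi\ll R,\qquad R^3\sim N\xi^{-3},\qquad \omega\ll\xi^{-2}\sim\omega g_N^{2/5}.$$

Thus $R$ is the radius of the condensate, $\xi^3$ its density and $\xi$ its healing length, up to constants. The error allowed in (1.1) is $o(N\xi^{-2})$, so we drop the constant $-\frac32\omega$ from $H_N$ and $E^{\rm GP}$. We put $h=-\Delta+V$, and we keep $h_0=h-\frac32\omega$ for the ideal gas.

Among densities of mass $N_0$, the functional $\mathcal E^{\rm TF}(\varrho)=\int(V\varrho+4\pi a\varrho^2)$ is minimized by

$$\rho^{\rm TF}=\frac{[\mu-V]_+}{8\pi a},\qquad \mu=\Big(\frac{15aN_0\omega^3}8\Big)^{2/5}\lesssim\xi^{-2}.$$

Completing the square gives $E^{\rm TF}=\mu N_0-4\pi a\int(\rho^{\rm TF})^2$ for the minimum, and $\mathcal E^{\rm TF}(\varrho)\ge E^{\rm TF}+4\pi a\|\varrho-\rho^{\rm TF}\|_2^2$. Smooth approximations of $\sqrt{\rho^{\rm TF}}$ on the scale $R$ have kinetic energy $O(NR^{-2})$. Consequently

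$$E^{\rm GP}=E^{\rm TF}+o(N\xi^{-2}),\qquad\big\|\phi^{\rm GP}-\sqrt{\rho^{\rm TF}}\big\|_2^2\le2\int\big[\rho^{\rm TF}-(\phi^{\rm GP})^2\big]_+=o(N).\tag{1.4}$$

### 1.8 Supplementary 2: The loop representation

Define the measures

$$\Lambda=\sum_{k\ge1}\frac1k\int dx\,W^k_{x,x},\qquad \Pi=\sum_{n\ge0}\frac{\Lambda^{\otimes n}}{n!}$$

on loops and on finite collections of loops. A path of duration $k$ consists of $k$ *legs*, each viewed as a path on $[0,1]$. For a collection $\Omega$, let $|\Omega|$ be the number of legs and $\Omega(t)$ the set of their positions at time $t$ modulo one. Put

$$U(\Omega)=\int_0^1\Big(\sum_{x\in\Omega(t)}V(x)+\sum_{\{x,y\}\subset\Omega(t)}v_N(x-y)\Big)dt.$$

For $M$ particles with the same $\omega$ and $a$, the Feynman–Kac formula [G] reads

$$Z_M=\int_{|\Omega|=M}e^{-U}d\Pi,\qquad Z_M\gamma_M(x,y)=\sum_{k\ge1}\int_{|\Omega|=M-k}\Pi(d\Omega)\int W^k_{x,y}(d\eta)\,e^{-U(\Omega\cup\eta)}.\tag{1.5}$$

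Unbounded $v$ are covered by monotone convergence. We write $P_M$ for the resulting probability measure and $\langle\cdot\rangle$ for expectation in $P_N$. The kernel $\gamma_M$ is nonnegative and positive definite. In particular $\gamma_M(x,y)^2\le\rho_M(x)\rho_M(y)$, where $\rho_M(x)=\gamma_M(x,x)$.

If $\eta_x$ denotes the loop through $x\in\Omega(0)$, started at $x$, the definition of $\Pi$ gives

$$\int\Pi(d\Omega)\sum_{x\in\Omega(0)}f(\eta_x,\Omega\setminus\eta_x)=\int\Pi(d\Omega)\sum_k\int dx\int W^k_{x,x}(d\eta)f(\eta,\Omega).\tag{1.6}$$

Two legs *collide* if their distance is at most $r_0a$ at some common time. Legs that do not collide do not interact. We will also use the following consequence of Jensen's inequality:

$$p_k(0)\int dx\,e^{-\int_0^kV(x+\eta(t))dt}\le(k\omega)^{-3}.\tag{1.7}$$

### 1.9 The proof strategy

Sections 2 and 3 prove (a). As in [DSY], we separate the condensate from the cloud in space. The lower bound also identifies the density in most small cells.

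Section 4 shows that w.o.p. *every* small cell well inside the condensate contains many particles, but not too many. For the lower bound we let a test path run until its first collision and then join it to the loop it meets.

Section 5 turns this into off-diagonal order. We reconnect short pieces of paths along a random chain of cells, by a move similar to the swap in the worm algorithm [BPS]. Averaging over random routes, and bounding a second moment by the encounters of two routes, is an idea from [BPP, AMMSS, GS]. It was applied to Bose gases in [O1, O2, O3], where local particle numbers are also controlled by localization and tilting. We use no result of these papers.

To obtain the exact condensate fraction, we apply the second moment method to *closed* chains. Their likelihood ratio is asymptotically equal to one after averaging. It also factorizes into the contributions of two open chains, and each of these gives a lower bound on an off-diagonal correlation.

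## 2 Proof of the upper bound

Fix $C_0$ such that $V\ge2\mu$ outside the ball $B_0=B(0,C_0R)$.

### 2.1 The condensate

**Lemma 2.1.** *Let $E^{\rm D}(n)$ be the ground state energy of $n$ particles in $B_0$ with Dirichlet boundary conditions. If $n\le N_0+o(N)$, then $E^{\rm D}(n)\le E^{\rm TF}+o(N\xi^{-2})$.*

*Proof.* Given $\epsilon>0$, choose a normalized $\phi=R^{-3/2}\phi_1(\cdot/R)\in C_c^\infty(B_0)$, with $\phi_1\ge0$ fixed, such that $\mathcal E^{\rm TF}(N_0\phi^2)\le E^{\rm TF}+\epsilon N\xi^{-2}$ for large $N$.

Let $b=\xi^{-4}$. By [LSSY, Appendix C] there is a function $0\le f\le1$, equal to one for $|x|\ge b$, with

$$\int\big(|\nabla f|^2+\tfrac12v_Nf^2\big)=\frac{4\pi a}{1-a/b}.$$

Set $\Psi_n=J\phi^{\otimes n}$ with $J=\prod_{i<j}f(x_i-x_j)$. Since $N\|\phi\|_\infty^2b^3\to0$, integrating out one particle gives $\|\Psi_n\|^2\ge(1-o(1))\|\Psi_{n-1}\|^2$. After an integration by parts, the energy of $\Psi_n$ is

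$$\int J^2\phi^{\otimes n}\sum_ih_i\phi^{\otimes n}+\int(\phi^{\otimes n})^2\Big(\sum_i|\nabla_iJ|^2+J^2\sum_{i<j}v_N(x_i-x_j)\Big).$$

Each term singles out at most three particles. We bound by one the remaining factors $f$ that involve these particles, and obtain

$$E^{\rm D}(n)\le(1+o(1))\Big(n\int|\phi\Delta\phi|+\mathcal E^{\rm TF}(n\phi^2)+n^3\|\phi\|_\infty^4\|\nabla f\|_1^2\Big).$$

The first and last terms are $o(N\xi^{-2})$, because $R\gg\xi$ and $\|\nabla f\|_1^2\lesssim ab^3$. ∎

### 2.2 The thermal cloud

Consider the canonical ideal gas. Its loop measure is $\Lambda_0=e^{-\int(V-3\omega/2)}\Lambda$, and its partition function $Z^0_n$ is nondecreasing in $n$ (Appendix A). Hence the intensities of loops and of pairs of loops are bounded by $\Lambda_0$ and $\Lambda_0\otimes\Lambda_0$.

Call a loop *short* if its duration is at most $\xi$, and put $b=a^{9/10}$. A loop is *bad* if one of the following holds:

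1. It is not short.
2. It is short and comes within distance one of $B_0$.
3. It is short and moves by more than $b$ in some time interval of length $a^2$.
4. It is short, and at some time $ja^2\in[0,1]$, $j\in\mathbb N_0$, one of its legs is within $3b$ of another leg of a short loop.

The legs of the remaining loops collide neither with each other nor with any path in $B_0$.

We estimate the expected number of bad loops of each kind.

- The first kind contributes $O(\ln N+N\xi^{-3})$, by (A.3).
- The second contributes at most $C\sum_{k\le\xi}k^{-5/2}(R+\sqrt k)^3\lesssim R^3$.
- The third contributes $O(Na)$, by (1.7) and Gaussian tails.
- For the fourth, let $\gamma_{\rm s}=\sum_{k\le\xi}e^{-kh_0}$. This kernel is bounded and has trace $O(N)$. The pair density of the short loops is at most $\gamma_{\rm s}(x,x)\gamma_{\rm s}(y,y)+\gamma_{\rm s}(x,y)^2$, so the contribution is $O(Na^{-2}b^3)=O(N\xi^{-7/2})$.

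In total there are $O(N\xi^{-3})$ bad loops on average. By (A.3) and (A.4), their expected number of legs is at most

$$\sum_{\xi<k\le N}\frac{Z^0_{N-k}}{Z^0_N}\operatorname{Tr}e^{-kh_0}+CN\xi^{-2}\le N_0+C'N\xi^{-2}.$$

### 2.3 The final estimate for the upper bound

By Markov's inequality, with probability at least $\frac14\xi^{-1/4}$ there are at most $L=N\xi^{-5/2}$ bad loops and they have at most $n_*=N_0+N\xi^{-1/4}$ legs.

Let $Y_m$ be the ideal gas weight of the collision-free collections with $m$ legs that keep distance one from $B_0$. Loops of duration at most $N$ have total $\Lambda_0$-measure $O(N)$. Therefore

$$\tfrac14\xi^{-1/4}Z_N^0\le\sum_{n\le n_*}Y_{N-n}\sum_{j\le L}\frac{(CN)^j}{j!}\le e^{CN\xi^{-5/2}\ln\xi}\sum_{n\le n_*}Y_{N-n}.$$

In (1.5) we now keep only unions of such a collection with a collection of loops inside $B_0$. This gives

$$Z_N\ge e^{-3\omega N/2}\sum_{n\le n_*}Y_{N-n}\,e^{-E^{\rm D}(n)}.$$

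With Lemma 2.1 we conclude that

$$F\le F_0+E^{\rm TF}+o(N\xi^{-2}).\tag{2.1}$$

## 3 Proof of the lower bound

For a state $\Gamma$ on Fock space with density $\rho_\Gamma$, let $\mathcal F(\Gamma)=\operatorname{Tr}H\Gamma-S(\Gamma)$, where $H=\bigoplus_MH_M$ and $S$ is the entropy.

We use Fock space localization as in [DSY, Lemma 3.1]. Given smooth $j_1,j_2$ with $j_1^2+j_2^2=1$, there is a state on two copies of Fock space whose total particle number is distributed as in $\Gamma$. Its marginals $\Gamma_1,\Gamma_2$ have the reduced density matrices $j_i^{\otimes k}\gamma_\Gamma^{(k)}j_i^{\otimes k}$, and $S(\Gamma)\le S(\Gamma_1)+S(\Gamma_2)$. The IMS formula and $v\ge0$ then give

$$\mathcal F(\Gamma)\ge\mathcal F(\Gamma_1)+\mathcal F(\Gamma_2)-\int\big(|\nabla j_1|^2+|\nabla j_2|^2\big)\rho_\Gamma.\tag{3.1}$$

We write $n_i$ for the mean particle number of $\Gamma_i$.

### 3.1 The condensate

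Tile space by cubes of side $\ell$. The *empirical density* $\varrho$ equals, on each cube, the number of particles in it divided by $\ell^3$.

**Lemma 3.1.** *Let $\xi^{-1/2}\le\ell\le1$ and $1\le A\le\xi$. Let $\Gamma$ be confined to a ball of radius $r$ and have mean particle number $n$. Then, with errors uniform in these data,*

$$\mathcal F(\Gamma)\ge\int V\rho_\Gamma+(1-o(1))4\pi a\Big\langle\int\varrho\min(\varrho,A\xi^3)\Big\rangle_\Gamma-o(\xi^{-2})n-C\xi^{3/4}r^3.$$

*Proof.* We combine a fraction $\epsilon=\xi^{-1/2}$ of the kinetic energy with $-S(\Gamma)$. The sum is at least $-\sum_kk^{-1}\operatorname{Tr}e^{k\epsilon\Delta_{\rm D}}\ge-C\epsilon^{-3/2}r^3$, where $\Delta_{\rm D}$ is the Dirichlet Laplacian of the ball.

To the rest we apply Neumann bracketing. Let $e(m)$ be the Neumann ground state energy of $m$ particles in one cube, and let $Y=4\pi ma^3/(3\ell^3)$. The Lieb–Yngvason bound ([LY], [LSSY, Theorem 2.4]) states that

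$$e(m)\ge4\pi am^2\ell^{-3}(1-CY^{1/17})$$

if $Y$ is small and $\ell/a>C'Y^{-6/17}$. Both conditions hold when $\xi^{29/10}\le m\ell^{-3}\le3\xi^4$.

For smaller $m$ we use $e(m)\ge0$ and $am\ell^{-3}=o(\xi^{-2})$. For $m\ge m_1=\lceil A\xi^3\ell^3\rceil$ we split the particles into groups with sizes in $[m_1,2m_1]$ and use the superadditivity of $e$. ∎

Now let $\Gamma$ be the canonical Gibbs state. Choose $j_1=1$ on $B_0$ and $j_1=0$ outside $2B_0$, with $|\nabla j_i|\lesssim1/R$. Fix $A$ with $A\xi^3\ge2\|\rho^{\rm TF}\|_\infty$. Since $V-\mu\ge-8\pi a\rho^{\rm TF}$, we have pointwise

$$4\pi a\varrho\min(\varrho,A\xi^3)+(V-\mu)\varrho\ge4\pi a\big([\rho^{\rm TF}-\varrho]_+^2-(\rho^{\rm TF})^2\big).$$

In $2B_0$ the potential $V$ varies by $o(\xi^{-2})$ over a cube. On the support of $\rho^{\rm TF}$, the law of $\varrho$ is the same in $\Gamma_1$ and $\Gamma$. Lemma 3.1 thus yields

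$$\mathcal F(\Gamma_1)-\mu n_1\ge E^{\rm TF}-\mu N_0+4\pi a\Big\langle\int[\rho^{\rm TF}-\varrho]_+^2\Big\rangle-o(N\xi^{-2}).\tag{3.2}$$

### 3.2 The thermal cloud

On the support of $j_2$, the function $V-\mu$ equals $\tilde V=\max(V-\mu,V/2)$. By the Golden–Thompson inequality,

$$\operatorname{Tr}e^{-k(-\Delta+\tilde V)}\le(k\omega)^{-3}\min(e^{k\mu},2^{3/2})\le(k\omega)^{-3}(1+k\mu+Ck^2\mu^2).$$

Let $z\le1$ be the fugacity in (A.5). We drop the interaction and minimize over all states, which gives

$$\mathcal F(\Gamma_2)-(\mu+\ln z)n_2\ge-\omega^{-3}\big(\operatorname{Li}_4(z)+\mu\operatorname{Li}_3(z)+C\mu^2\big).$$

Since $n_2\ln z\ge N\ln z$, it follows from (A.5) that

$$\mathcal F(\Gamma_2)-\mu n_2\ge F_0-\mu(N-N_0)-o(N\xi^{-2}).\tag{3.3}$$

### 3.3 The final estimate for the lower bound

We add (3.2) and (3.3) and use $n_1+n_2=N$. The last term in (3.1) is $O(NR^{-2})$. Together with (2.1) and (1.4), this proves Theorem 1.1(a).

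It also shows that the nonnegative term in (3.2) is $o(N\xi^{-2})$. By the Cauchy–Schwarz inequality,

$$\Big\langle\int[\rho^{\rm TF}-\varrho]_+\Big\rangle=o(N)\qquad\text{for }\xi^{-1/2}\le\ell\le1.\tag{3.4}$$

## 4 Proof of the local bounds

From now on $\xi\ge\lambda^{q_0/5}$. Only finitely many powers of $\lambda$ will occur, and none of them depends on $q_0$. We take $q_0$ so large that each of them is $o(\xi^{1/10})$.

Until the end of Section 5.3 we assume $N_0\gtrsim N$, so that $\mu\sim\xi^{-2}$. We fix $\theta\in(0,1/10)$. Constants may depend on $\theta$, but exponents do not. Set

$$d=\xi^{-5/4},\qquad\kappa=\xi^{-5/2},\qquad\nu=\lambda^6\xi^{-2},\qquad k_1=\lfloor1/\nu\rfloor.$$

### 4.1 Preparatory lemmas

A path is *$C$-regular* if

$$|\eta(t)-\eta(t')|\le C\lambda\big(a+|t-t'|^{1/2}\big)\qquad\text{for }|t-t'|\le1,$$

and *regular* if this holds with $C=1$. For each fixed $C>0$, Brownian motions and Brownian loops of duration at most $N$ are $C$-regular w.o.p. This follows from Gaussian tails on a time grid of spacing $a^2$.

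If two $C$-regular paths collide in an interval $I$ of length at least $a^2$, then

$$\int_I\mathbf 1\big(|\eta(t)-\eta'(t)|\le b\big)\,dt\ge a^2,\qquad b=C'\lambda a.\tag{4.1}$$

We use this with $C\le4$ and keep this value of $b$. Note that $a^{-2}b^3\preceq a$.

A point is *clear* of a family of paths at time $t$ if its distance from each of their positions at that time is at least $d$.

**Lemma 4.1.** *Consider a family of regular paths on an interval of length $t_0\in[\lambda^{-4},1]$, of which $\preceq\xi^3$ visit $B(x,6\lambda)$. Let $|x-y|\le3\lambda\sqrt{t_0}$. Assume that $x$ is clear at the initial time and $y$ is clear at the final time. Then the Brownian bridge from $x$ to $y$ collides with the family with probability $\preceq\xi^{-3/4}$.*

*Proof.* The bridge is $4$-regular w.o.p. In that case it can meet only the paths that visit $B(x,6\lambda)$, and only at times whose distance $t$ from the ends of the interval satisfies $t\succeq d^2$. Its density at such a time is $O(t^{-3/2})$. By (4.1), the probability is $\preceq\xi^3a/d=\xi^{-3/4}$. ∎

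The next lemma is a lower bound on the chemical potential.

**Lemma 4.2.** *For $N\le M\le2N$ we have $Z_M\lesssim e^{-(1-2\theta)\mu(M-N)}Z_N$.*

*Proof.* Let $0\le\chi\le1$ be a bump function on the scale $R$, supported in $\{(1-\theta)\mu\le V\le\mu\}$. Put $m_M=\int\chi\rho_M$. Estimate (3.4) holds along every sequence $M\in[N,2N]$, and the Thomas–Fermi density increases with $M$. Hence $m_M\sim N$ uniformly in this range.

Dropping the interaction of the first leg of $\eta$ in (1.5) gives the pointwise bound

$$Z_M\gamma_M\le Z_{M-1}\big(e^{-h}+e^{-h}\gamma_{M-1}\big).\tag{4.2}$$

Within distance $\sqrt R$ of the support of $\chi$ we have $V\ge(1-\theta)\mu-o(\mu)$. A Brownian path travels that far in unit time with probability $O(R^{-2})$. We also have $2\gamma_{M-1}(x,y)\le\rho_{M-1}(x)+\rho_{M-1}(y)$ and $|p_1*\chi-\chi|\lesssim R^{-2}$. Integrating the diagonal of (4.2) against $\chi$ therefore gives

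$$Z_Mm_M\le Z_{M-1}\big(e^{-(1-\theta)\mu+o(\mu)}m_{M-1}+CR^3+CNR^{-2}\big).$$

The last two terms are $o(N\mu)$. So $Z_Mm_M\le e^{-(1-2\theta)\mu}Z_{M-1}m_{M-1}$ for $N<M\le2N$, and the claim follows by iteration. ∎

### 4.2 An ensemble with fluctuating particle number

Define weights by

$$w(M)=\begin{cases}e^{-\nu(N-M)},&0\le M\le N,\\ e^{(1-3\theta)\mu(M-N)},&N\le M\le2N,\\0,&M>2N.\end{cases}$$

They satisfy

$$e^{(1-3\theta)\mu}\le w(M+1)/w(M)\le e^\nu\qquad\text{for }M<2N.\tag{4.3}$$

For a function $u$ with $\|u\|_\infty\le2\kappa$, replace $V$ by $V+u$ in $U$ and set $\mathbb P_u=\Xi_u^{-1}w(|\Omega|)e^{-U}\Pi$, with $\Xi_u$ the normalization. This measure represents the Fock space state that minimizes

$$\mathcal F(\Gamma)+\int u\rho_\Gamma-\langle\ln w(\hat N)\rangle_\Gamma,\tag{4.4}$$

where $\hat N$ is the number operator. Let $\gamma^u$ be its density matrix and $\rho^u$ its density.

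Let $f\ge0$ depend on one leg $\eta$ and on the family $\mathcal Y$ of the other legs. We apply (1.6) and (4.3) and drop the interaction of $\eta$. This gives the Ginibre-type bound

$$\mathbb E_u\sum_\eta f(\eta,\mathcal Y)\le2\iint\big(\delta(x-y)+\gamma^u(y,x)\big)\sup_{\mathcal Y}\int W^1_{x,y}(d\eta)\,e^{-\int V}f(\eta,\mathcal Y)\,dx\,dy.\tag{4.5}$$

**Lemma 4.3.** *Under $\mathbb P_u$, w.o.p. all loops are regular and $|\Omega|\le3N/2$. Moreover,*

$$\mathbb P_0(|\Omega|=N)\gtrsim N^{-2},\qquad Z_{N-1}\lesssim NZ_N.\tag{4.6}$$

*In particular, events that hold w.o.p. under $\mathbb P_0$ also do so under $P_N$.*

*Proof.* In (4.5) let $f$ indicate that $\eta$ is not $\frac12$-regular. The first term is negligible by (1.7). The second is negligible because $2\gamma^u(y,x)\le\rho^u(x)+\rho^u(y)$ and $\int\rho^u\le2N$. This proves regularity. Lemma 4.2 gives $\mathbb P_u(|\Omega|>3N/2)\lesssim Ne^{-\theta\mu N/2+6\kappa N}$, which is negligible.

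Let $M$ maximize $w(M)Z_M$ over $M\le N$. By Lemma 4.2, $\Xi_0\lesssim Nw(M)Z_M$. Hence all loops are regular w.o.p. under $P_M$ as well.

Fix a regular configuration with $M$ legs. Add a Brownian loop of duration $k\le k_0=\lfloor\lambda^{-4}\xi^2\rfloor$ whose starting point is uniform in $B(0,R)$. By (4.1), it collides with the configuration with probability $O(\lambda^3akNR^{-3})=o(1)$, and with itself with probability $O(\lambda^3ak^2)=o(1)$. Its potential energy is $o(1)$ w.o.p. Thus (1.6) gives $(M+k)Z_{M+k}\gtrsim R^3k^{-3/2}Z_M$, and so

$$Z_{M+k}\ge Z_M/(2N)\qquad\text{for }0\le k\le k_0.$$

Since $e^{\nu k_0}\gg N$, maximality forces $M>N-k_0$. Therefore $Z_N\ge w(M)Z_M/(2N)$, which implies both bounds in (4.6). ∎

### 4.3 The upper bound on the density

Call a family of legs *tame* if all of them are regular and each unit ball centered in $B(0,N)$ is visited by at most $\lambda^{q_1}\xi^3$ of them. Here $q_1$ is a sufficiently large universal number.

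**Lemma 4.4.** *We have $\|\rho^u\|_\infty\preceq\xi^3$. If $\|u\|_\infty\le\kappa$, the legs are tame w.o.p. under $\mathbb P_u$.*

*Proof.* Put $r=\nu^{-1/2}$ and $m=\sup_z\int_{B(z,r)}\rho^u$. Localize the minimizer $\Gamma$ of (4.4) with $j_1=1$ on $B(z,r)$ and $j_1=0$ outside $B(z,2r)$. Then $n_1\lesssim m$, and (4.3) gives $\langle\ln w\rangle_\Gamma\le\langle\ln w\rangle_{\Gamma_2}+\nu n_1$. Using $\Gamma_2$ as a trial state in (4.4), we obtain from (3.1)

$$\mathcal F(\Gamma_1)\lesssim\nu m.$$

Next apply Lemma 3.1 with $\ell=1$ and $A=\lambda^7$. Since $\varrho\min(\varrho,A\xi^3)\ge A\xi^3(\varrho-A\xi^3)$, we find

$$\mathcal F(\Gamma_1)\ge\lambda\nu n_1-CA^2\xi r^3.$$

Taking the supremum over $z$ shows that $m\preceq\xi^3r^3$.

The analogue of (4.2) is $\gamma^u\le e^{2\nu}(e^\Delta+e^\Delta\gamma^u)$. Iterating it $k_1$ times gives

$$\rho^u(x)\lesssim1+\int p_{k_1}(x-y)\gamma^u(y,x)\,dy\lesssim1+\big(\rho^u(x)\,mr^{-3}\big)^{1/2}.$$

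This proves the first claim.

Let $\|u\|_\infty,\|u'\|_\infty\le\kappa$ and $0<s\le1$. Hölder's inequality for traces and the convexity of $u\mapsto\ln\Xi_u$ give

$$\mathbb E_u\exp\Big(-\int_0^s\sum_{x\in\Omega(t)}u'(x)\,dt\Big)\le\Big(\frac{\Xi_{u+u'}}{\Xi_u}\Big)^s\le\exp\Big(-s\int u'\rho^{u+u'}\Big).\tag{4.7}$$

Take $s=1$ and $u'=-\kappa\mathbf 1_{B(z,3\lambda)}$. Since $\kappa\xi^3=\xi^{1/2}$, the time average of the number of particles in $B(z,3\lambda)$ is $\preceq\xi^3$ w.o.p. A regular leg that visits $B(z,2)$ stays in $B(z,3\lambda)$. A union bound over $z\in\mathbb Z^3\cap B(0,2N)$ finishes the proof. ∎

### 4.4 The lower bound on the density

**Lemma 4.5.** *If $\|u\|_\infty\le\kappa$ and $V(z)\le(1-6\theta)\mu$, then $\rho^u(z)\succeq\xi^3$.*

*Proof.* Let $\alpha=\theta\mu/2$. Let $X$ be the Ornstein–Uhlenbeck process with generator $\Delta-\alpha(x-z)\cdot\nabla$, started at $z$ and independent of $\Omega$. We write $\mathbf P$ and $\mathbf E$ for the joint law and expectation.

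On $[0,t]$, the density $D_t$ of $X$ with respect to Wiener measure is at most $\exp(\frac32\alpha t-\frac{\alpha^2}4\int_0^t|X-z|^2)$. Since $\omega\ll\alpha$, we have $V(x)\le(1-5\theta)\mu+\alpha^2|x-z|^2/4$. Hence

$$D_t\le\exp\Big((1-4\theta)\mu t-\int_0^t(V+u)(X)\Big).\tag{4.8}$$

Put $k_*=\lceil\lambda^2\xi^2\rceil$. Up to time $k_*+1$, the path $X$ is regular and stays in $B(z,\lambda\xi)$ w.o.p. Let $\mathsf T$ be the first time $t$ at which $X_t$ is within $r_0a$ of $\Omega(t)$ or of one of the points $X_{t-1},X_{t-2},\dots$

*Step 1: A collision occurs.* Use $X$ as the open path in (1.5). By (4.3) and (4.8),

$$\int_{B(z,\lambda\xi)}\gamma^u(z,y)\,dy\ge e^{\theta\mu k_*}\,\mathbf P\big(\mathsf T>k_*,\ |\Omega|\le3N/2,\ |X_{k_*}-z|<\lambda\xi\big).$$

The left side is $\preceq\xi^6$, while $\mu k_*\gtrsim\lambda^2$. So $\mathsf T\le k_*$ w.o.p.

By (4.1), a self-collision before time $k_*$ has probability $\preceq ak_*^2\preceq\xi^{-1}$. A collision with $\Omega$ before time one has probability $\preceq a\|\rho^u\|_\infty\preceq\xi^{-2}$. Thus, with probability $1-o(1)$, we have $\mathsf T\in[1,k_*]$ and the collision is with $\Omega$.

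*Step 2: The surviving path sees a high density.* Write $t'=t-\frac12$. Let $\mathcal A_t$ be the event that $\mathsf T>t'$, that $X$ is regular and in $B(z,\lambda\xi)$ up to time $t'$, and that $\Omega$ has the properties in Lemmas 4.3 and 4.4.

After a collision, regular paths stay within distance $b$ for a time $a^2$. Step 1 therefore implies

$$\frac{a^2}2\le\int_1^{k_*+1}dt\ \mathbf E\,\mathbf 1_{\mathcal A_t}\sum_{x\in\Omega(t)\cap B(X_{t'},\lambda)}\mathbf 1(|X_t-x|\le b).$$

On $\mathcal A_t$ the drift at $X_{t'}$ is $O(\lambda/\xi)$. So the Gaussian transition density from $X_{t'}$ is $\lesssim p_{1/2}(X_{t'}-x)$ on $B(x,b)$. Consequently there is a $t\in[1,k_*+1]$ with

$$\mathbf E\,\mathbf 1_{\mathcal A_t}\sum_{x\in\Omega(t)\cap B(X_{t'},\lambda)}p_{1/2}(X_{t'}-x)\gtrsim\frac{a^2}{b^3k_*}\succeq\xi^3.\tag{4.9}$$

We fix this $t$.

*Step 3: Removing unfavorable terms.* Let $\mathcal Y_x$ consist of the paths of $\Omega$ on $[t',t]$ other than the one ending at $x$, together with the pieces $X|_{[t'-j,t-j]}$ for $1\le j\le t$. Here $X=z$ at negative times. We remove four types of terms from (4.9).

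- The point $X_{t'}$ is within $d$ of $\Omega(t')$ or of some $X_{t'-j}$. This has probability $\preceq(\xi^3+k_*)d^3$, and the sum is $\preceq\xi^3$ by tameness.
- The point $x$ is within $d$ of some $X_{t-j}$. By independence, these terms contribute $\preceq k_*d^3\xi^3$.
- The point $x$ is within $d$ of another point of $\Omega(t)$. The law of $\Omega(t)$ does not depend on $t$, so we may apply (4.5) to midpoints of legs. When unit balls contain $\preceq\xi^3$ points, the set in question has volume $\preceq\xi^3d^3$ per unit ball. Since $\gamma^u\preceq\xi^3$, the contribution is $\preceq\xi^6d^3$.
- The loop through $x$ has duration at most $k_1+1$. By (1.6), such points have density at most $\sum_{k\le k_1+1}e^{2\nu k}p_k(0)\lesssim1$.

All four contributions are $\preceq\xi^{9/4}$, so (4.9) remains valid.

For each remaining $x$, continue $X$ from time $t'$ by a Brownian bridge to $x$. By Lemma 4.1, with probability at least $\frac12$ this bridge avoids $\mathcal Y_x$ and has potential energy at most one.

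Let $\sigma=k_1+t-\lfloor t\rfloor$, and let $\eta$ be the piece of duration $\sigma$ that ends at $x$ on the loop through $x$. Using (4.8), we obtain

$$\mathbb E_u\,\mathbf 1(|\Omega|\le\tfrac32N)\sum_x\int W^t_{z,x}(dX)\,e^{(1-4\theta)\mu t-\int(V+u)(X)}\,\mathbf 1_{\rm free}\succeq\xi^3.\tag{4.10}$$

The sum runs over those $x\in\Omega(t)\cap B(z,2\lambda\xi)$ that lie on loops of duration greater than $\sigma$. "Free" means that $X$ collides neither with itself nor with $\Omega\setminus\eta$.

*Step 4: Replacing $\eta$ by $X$.* The piece $\eta$ starts at a point $y\in\Omega(0)$. We apply (1.6) at $y$. The loop, of duration $k$, splits into $\eta$ and a remainder $\eta'$, with measure $W^\sigma_{y,x}(d\eta)W^{k-\sigma}_{x,y}(d\eta')\,dx\,dy$.

The concatenation of $X$ and $\eta'$ is an open path from $z$ to $y$ of integer duration $k+\lfloor t\rfloor-k_1$. Integration over $x$ produces its bridge measure. If $X$ is free, the old and new configurations satisfy

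$$U_{\rm old}+\int_0^t(V+u)(X)\ge U_{\rm new}-\kappa\sigma,\qquad w(|\Omega|)\,e^{(1-4\theta)\mu t}\lesssim w\big(|\Omega|+\lfloor t\rfloor-k_1\big).$$

The second bound uses (4.3) and $\nu k_1\le1$.

After these estimates the integrand no longer depends on $\eta$. Its integral is $p_\sigma(y-x)\le\psi(y)$, where $\psi(y)=\sup_{|x-z|\le2\lambda\xi}p_\sigma(y-x)$ satisfies $\int\psi\preceq1$. Comparing with (1.5), we find

$$\xi^3\preceq\int\gamma^u(z,y)\psi(y)\,dy\preceq\rho^u(z)^{1/2}\xi^{3/2}.\qquad∎$$

### 4.5 Short pieces of paths

We return to $P_N$ and set

$$\ell=\tau=\lambda^{-4},\qquad s=\lambda^{-14},\qquad I=[2s,2s+\tau],\qquad p=p_\tau(0).$$

The cubes of a grid with side $\ell$ are called *cells*. Two cells, possibly equal, are *neighbors* if their centers are at most $2\lambda\ell$ apart. Note that $\lambda\ell\ll\sqrt\tau$. Let $\mathcal D$ be the set of cells contained in $\{V\le(1-6\theta)\mu\}$, and let $\rho_c$ be the value of $\rho^{\rm TF}$ at the center of $c$.

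Let $n_{cc'}$ count the legs that lie in $c$ at the beginning of $I$, lie in $c'$ at its end, and are clear of all other legs at both times.

**Proposition 4.1.** *W.o.p., $n_{cc'}\ge\xi^2$ for all neighbors $c,c'\in\mathcal D$. Moreover, uniformly for all but a fraction $o(1)$ of the cells $c\in\mathcal D$,*

$$P_N\big(n_{cc}\ge(1-5\theta)p\ell^6\rho_c\big)=1-o(1).\tag{4.11}$$

*Proof.* Divide $c$ into $\lceil\lambda\rceil^3$ equal cubes, and remove the outer layer to obtain $c^\circ$. Let $m_c$ be the number of legs that start in $c^\circ$.

Apply (4.7) with $u=0$ and $u'=\kappa\mathbf 1_Q$, where $Q$ is the cube of side $\ell/2$ concentric with $c$. By Lemma 4.5, the average over $[0,s]$ of the number of particles in $Q$ is $\succeq\xi^3$ w.o.p. Regular legs move by at most $2\lambda^{-6}$ during this time. So $m_c\ge\xi^{5/2}$ w.o.p.

Next, (3.4) for the finer grid shows that $P_N(m_c<(1-\theta)\ell^3\rho_c)=o(1)$ for all but a fraction $o(1)$ of the cells. It therefore suffices to prove, for $m\ge\xi$ and some $q=(1-o(1))p\ell^3$, that

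$$P_N\big(n_{cc'}\le(1-3\theta)qm\big)\le\theta^{-1}P_N(m_c<m)+\text{negligible}.\tag{4.12}$$

Put $L=\lceil\lambda^2\rceil$. For a leg $\eta$, let $t_-$ be the first of the times $js/L$ at which it is clear of the other legs, and $t_+$ the last such time among the $1-js/L$, where $1\le j\le L$. Call $\eta$ *eligible* if it starts in $c^\circ$, the other legs are tame, both times exist, and

$$|\eta(t_-)-\eta(0)|\le2\lambda^{-6},\qquad|\eta(t_+)-\eta(t_-)|\le2\lambda.$$

At each of these grid times a Brownian bridge has conditional density $\preceq1$, given its position at the earlier ones. Within distance $2\lambda$ of $c$, the points that are not clear of a tame family have volume $\preceq\xi^{-3/4}$. Hence the probability that a bridge is regular and one of $t_\pm$ does not exist is at most $2^{1-L}$. By (4.5) and Lemmas 4.3 and 4.4, the number $m^*$ of eligible legs equals $m_c$ w.o.p.

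Condition on the other legs, on $t_\pm$, and on $\eta$ outside $(t_-,t_+)$. These data determine whether $\eta$ is eligible. The missing piece is a Brownian bridge weighted by a factor at most one and then normalized.

For an eligible leg, this factor is $1-o(1)$ except on a set of bridge probability $\preceq\xi^{-3/4}$, by Lemma 4.1. The bridge is in $c$ at time $2s$ w.o.p. Given this, it is in $c'$ at time $2s+\tau$ with probability $(1+o(1))p\ell^3$, because its mean displacement is $O(\lambda\tau)\ll\sqrt\tau$. It fails to be clear at one of these two times with probability $\preceq\xi^{-3/4}$. Thus an eligible leg is counted in $n=n_{cc'}$ with conditional probability at least $q=(1-o(1))p\ell^3$.

Let $n^{(\eta)}$ be the count after deleting $\eta$. Then $|n-n^{(\eta)}|\le C_1$ for a universal $C_1$. Indeed, the points that become clear are $d$-separated and lie within $d$ of $\eta$. For nonincreasing $f\ge0$ it follows that

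$$\langle nf(n)\rangle\ge\Big\langle\sum_{\eta\text{ counted}}f(n^{(\eta)}+C_1)\Big\rangle\ge q\Big\langle\sum_{\eta\text{ eligible}}f(n^{(\eta)}+C_1)\Big\rangle\ge q\langle m^*f(n+2C_1)\rangle.$$

Choose $f(n)=\exp\big(-\frac\theta{2C_1}[n-(1-3\theta)qm]_+\big)$. The left side is at most $(1-2\theta)qm\langle f(n)\rangle$ plus a negligible term. The right side is at least $(1-\theta)qm\big(\langle f(n)\rangle-P_N(m^*<m)\big)$. This proves (4.12). ∎

## 5 Proof of the asymptotics of the one-particle density matrix

The main step is the following bound.

**Proposition 5.1.** *If $N_0\gtrsim N$ and $\phi=\phi^{\rm GP}/\sqrt{N_0}$, then $\langle\phi,\gamma_N\phi\rangle\ge N_0-o(N)$.*

We deduce it from a bound on a time-displaced correlation. With $\hat a^*,\hat a$ the creation and annihilation operators, let

$$G(f,g)=Z_N^{-1}\operatorname{Tr}\big[e^{-(1-\tau)H_N}\hat a^*(g)\,e^{-\tau H_{N-1}}\hat a(f)\big].$$

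This is a symmetric bilinear form on real functions, and it is nonnegative if $f,g\ge0$. Let $\|f\|_2=1$. Expanding in eigenbases and using Hölder's inequality, we get

$$G(f,f)\le\langle f,\gamma_Nf\rangle^{1-\tau}\big(NZ_{N-1}/Z_N\big)^\tau\le(1+o(1))\langle f,\gamma_Nf\rangle^{1-\tau}.\tag{5.1}$$

The last step uses (4.6) and $\tau\ln N\to0$.

### 5.1 Matchings

Under $P_N$, the restrictions of the legs to $I$ have the law

$$\Phi(\mathbf x,\mathbf y)\,e^{-U_I}\prod_{i=1}^NW^\tau_{x_i,y_i}(d\eta_i)\,d\mathbf x\,d\mathbf y.$$

Here $U_I$ is the part of $U$ from the interval $I$, and $Z_N\Phi$ is the kernel of $e^{-(1-\tau)H_N}$ on the symmetric space. In particular, $\Phi\ge0$ is symmetric in $\mathbf x$ and in $\mathbf y$ separately.

We keep only those $\mathbf x$ that have at most $\lambda^{q_1}\xi^3$ points in each unit ball centered in $B(0,N)$. A point $x_i$ is *clear* if its distance from all other points of $\mathbf x$ is at least $d$, and likewise for $y_j$.

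A *link* is a regular path on $I$ from some $x_i$ to some $y_j$. It has *type* $(c,c')$ if its endpoints are clear and lie in $c$ and $c'$. A *matching* $\mathsf m$ is a set of links that uses each point at most once, and $n_{cc'}(\mathsf m)$ is its number of links of type $(c,c')$.

Define a measure $\mathcal M$ on matchings as follows. Integrate over $(\mathbf x,\mathbf y)$ with weight $\Phi/N!$, sum over the sets of index pairs, and integrate over regular paths with $e^{-U_I}\prod W^\tau$. The symmetry of $\Phi$ has two consequences.

- On perfect matchings, $\mathcal M$ is $P_N$ with a negligible event removed. We keep the notation $\langle\cdot\rangle$ for this integral.
- The matchings with $N-1$ links, whose unused points are an $x_i\in c$ and a $y_j\in c'$, have mass at most $G(\mathbf 1_c,\mathbf 1_{c'})$. Indeed, there are $N\cdot N!$ sets of $N-1$ index pairs, and the operators $\hat a,\hat a^*$ supply the factor $N$.

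Let $A$ be a set of disjoint pairs $(x,y)$ of clear points that are not used by $\mathsf m$. Assume that the two points of each pair lie in neighboring cells of $\mathcal D$. Put

$$K(A|\mathsf m)=\int_{\rm regular}e^{-U_I(\eta|\mathsf m)}\prod_{(x,y)\in A}W^\tau_{x,y}(d\eta_{xy}),$$

where $U_I(\eta|\mathsf m)$ collects the terms of $U_I$ that involve a new link. All estimates below are uniform in the matchings and cells.

**Lemma 5.1.** *There is an $\epsilon\preceq\xi^{-3/4}$ such that the following holds.*

*(i) Adding a pair $(x,y)$ to $A$ multiplies $K$ by $(1+O(\epsilon))p_\tau(x-y)$. Moreover, $p_\tau(x-y)=(1+o(1))p$.*

*(ii) Adding to $\mathsf m$ a link that uses no point of $A$ multiplies $K$ by a factor in $[1-j\epsilon,1]$. Here $j$ is the number of pairs in $A$ that start within distance $\frac12$ of the link's starting point.*

*Proof.* Links move by at most $2/\lambda$. So Lemma 4.1 applies to one new link, for every position of all the others. The corresponding bridge is regular w.o.p., and its potential energy is $O(\xi^{-2})$. This gives (i).

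The same estimate shows that, under the normalized integrand of $K$, the conditional law of each new link is at most twice the law of a bridge. By Lemma 4.1, each of the $j$ nearby links collides with the added one with probability at most $\epsilon$. The others cannot reach it. This gives (ii). ∎

### 5.2 Reconnection along a chain

A *chain* $\pi$ is a sequence $c_0,\dots,c_n$ of distinct cells of $\mathcal D$, with $n\ge2$. An *open* chain has the steps $e=(c_k,c_{k+1})$ for $k<n$. A *closed* chain has the further step $(c_n,c_0)$. The two cells of each step must be neighbors.

A *selection* $\mathsf r\subset\mathsf m$ consists of one link of type $(c_k,c_k)$ for each $k$. Denote the endpoints of this link by $x^k,y^k$. Let $A(\mathsf r)$ be the set of the pairs $(x^k,y^k)$, and let $A'(\mathsf r)$ be the set of the pairs $(x^k,y^{k+1})$, one for each step. Define

$$X_\pi(\mathsf m)=\prod_e\frac1{n_e(\mathsf m)+1}\ \sum_{\mathsf r}\frac{K(A'(\mathsf r)\,|\,\mathsf m\setminus\mathsf r)}{K(A(\mathsf r)\,|\,\mathsf m\setminus\mathsf r)}.\tag{5.2}$$

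This is the likelihood ratio of the following random operation $\mathcal T_\pi$. If $\pi$ is closed, its input is a perfect matching. If $\pi$ is open, its input has $N-1$ links, and the unused points are a clear $y_j\in c_0$ and a clear $x_i\in c_n$.

For each step $e$, remove a uniformly chosen link of type $e$; if there is none, discard the configuration. Every $c_k$ now contains exactly one unused point of $\mathbf x$ and one of $\mathbf y$. Join them, sampling the new links jointly from the normalized integrand of $K$. The output is a perfect matching. We write $\mathcal T_\pi f$ for the expectation of $f$ at the output, with value zero if the configuration is discarded.

**Lemma 5.2.** *For $f\ge0$ we have $\langle X_\pi f\rangle=\int_{\rm inputs}\mathcal T_\pi f\,d\mathcal M$. In particular,*

$$\langle X_\pi\rangle\le1\quad(\pi\text{ closed}),\qquad\langle X_\pi\rangle\le G(\mathbf 1_{c_0},\mathbf 1_{c_n})\quad(\pi\text{ open}).\tag{5.3}$$

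*Proof.* Let $\mathsf n$ run over the matchings whose unused points are exactly one clear point of $\mathbf x$ and one of $\mathbf y$ in each $c_k$. Such an $\mathsf n$ determines $A$ and $A'$. An input that contains $\mathsf n$ has $n_e(\mathsf n)+1$ links of type $e$, and an output has $n_e(\mathsf n)$. Therefore both sides equal

$$\int\mathcal M(d\mathsf n)\prod_e\frac1{n_e(\mathsf n)+1}\,\frac{K(A'|\mathsf n)}{K(A|\mathsf n)}\int_{\rm regular}f(\mathsf n\cup\eta)\,e^{-U_I(\eta|\mathsf n)}\prod_{(x,y)\in A}W^\tau_{x,y}(d\eta_{xy}).\qquad∎$$

Let $\mathcal G_j$ be the set of matchings with $n_{cc'}\ge j$ for all neighbors in $\mathcal D$. Put $\mathcal G=\mathcal G_{\xi+1}$ and $\delta=\xi^{-1/2}$.

**Lemma 5.3.** *Let $\pi,\tilde\pi$ be closed chains. Let $\mathcal O(\pi,\tilde\pi)$ be the number of cells of $\pi$ within distance two of $\tilde\pi$. Then*

$$\langle\mathbf 1_{\mathcal G}X_\pi\rangle\ge1-o(1),\qquad\langle\mathbf 1_{\mathcal G}X_\pi X_{\tilde\pi}\rangle\le e^{2\delta\mathcal O(\pi,\tilde\pi)}.\tag{5.4}$$

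*Proof.* We have $\mathcal T_\pi\mathbf 1_{\mathcal G}=1$ on $\mathcal G_{\xi+2}$. So the first bound follows from Lemma 5.2 and Proposition 4.1.

For the second bound, add a link $\eta$ to a matching $\mathsf m\in\mathcal G_\xi$. If $\eta$ starts at distance greater than one from $\tilde\pi$, then $X_{\tilde\pi}$ does not change. We claim that in any case $\ln X_{\tilde\pi}$ changes by at most $\delta$. There are three effects in (5.2).

1. At most one $n_e$ increases by one. This gives a factor $1+O(1/\xi)$.
2. Every existing summand changes by a factor $1+O(\epsilon\ell^{-3})$, by Lemma 5.1(ii).
3. If $\eta$ has type $(c,c)$ with $c\in\tilde\pi$, new selections appear. In such a selection, replace $\eta$ by any link $\eta'\in\mathsf m$ of the same type. This alters at most three pairs in $A$ and $A'$, and one of the unselected links. By Lemma 5.1, the new summand is at most twice the resulting summand of $X_{\tilde\pi}(\mathsf m)$. Averaging over $\eta'$ shows that the new summands add a fraction at most $2/\xi$.

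This proves the claim.

Suppose now that $\mathcal T_\pi$ maps $\mathsf m'$ to $\mathsf m\in\mathcal G$. Both arise from a common matching in $\mathcal G_\xi$ by adding one link that starts in each cell of $\pi$. Hence $X_{\tilde\pi}(\mathsf m)\le e^{2\delta\mathcal O}X_{\tilde\pi}(\mathsf m')$. Apply Lemma 5.2 with $f=\mathbf 1_{\mathcal G}X_{\tilde\pi}$, and then (5.3). ∎

### 5.3 The off-diagonal elements of $\gamma_N$

Let $\mathcal D'$ be the set of cells in $\{V\le(1-7\theta)\mu\}$. Take $c,c'\in\mathcal D'$ whose centers $z,z'$ are at least $\sqrt R$ apart.

Put $n=\lceil|z-z'|/(\lambda\ell)\rceil$ and $\bar k=\min(k,n-k)$. Choose orthonormal vectors $e_1,e_2$ perpendicular to $z'-z$. Let $\sigma^+,\sigma^-$ be independent simple random walks on $\mathbb Ze_1+\mathbb Ze_2$, started at zero. For $0\le k\le n$, let $c_k^\pm$ be the cell containing

$$z+\tfrac kn(z'-z)+\ell\big(\pm2\bar k\,e_1+\sigma^\pm_{\bar k}\big).$$

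These points stay within $O(R/\lambda)$ of the segment from $z$ to $z'$, so all the cells lie in $\mathcal D$. Consecutive cells are neighbors, and different values of $k$ give different cells. The displacement in the direction $\pm e_1$ is at least $\ell\bar k$, so the two sequences share only $c$ and $c'$.

We obtain an open chain $\pi^+$ from $c$ to $c'$ and, by reversing the second sequence, an open chain $\pi^-$ from $c'$ to $c$. Together they form a closed chain $\pi$. Call $c^\pm_k$ *central* if $\bar k>\lambda^5$. A central cell has distance at least $\lambda/2$ from every possible chain of the opposite sign. We write $\mathsf E$ for the average over the walks.

**Lemma 5.4.** *The function $Y=\mathbf 1_{\mathcal G}\,\mathsf EX_\pi$ satisfies $\langle(Y-1)^2\rangle=o(1)$.*

*Proof.* By (5.4) it suffices to show that $\mathsf Ee^{2\delta\mathcal O(\pi,\tilde\pi)}=1+o(1)$, where $\tilde\pi$ is an independent copy of $\pi$.

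Suppose that a central cell $c^\pm_k$ is within distance two of $\tilde\pi$. Then it is that close to some $\tilde c^\pm_j$ of the same sign, with $|j-k|\lesssim\lambda^3$. This forces $|\sigma^\pm_{\bar k}-\tilde\sigma^\pm_{\bar k}|\le\lambda^5$. Hence

$$\mathcal O\le C\lambda^5+2L^++2L^-,\qquad L^\pm=\#\{k\le n:|\sigma_k^\pm-\tilde\sigma_k^\pm|\le\lambda^5\}.$$

After $k$ steps, the difference of two planar walks is at any given site with probability $O(1/(k+1))$. So for every starting point, the mean of $L^\pm$ is at most $\bar L=C\lambda^{11}$. The Markov property gives $\mathsf E(L^\pm)^j\le j!\,\bar L^j$, as in Khas'minskii's lemma. Since $\delta\bar L\to0$, the claim follows. ∎

**Lemma 5.5.** *On $\mathcal G$ we have $X_{\pi^+}X_{\pi^-}=(1+o(1))\,p^{-2}\,n_{cc}\,n_{c'c'}\,X_\pi$.*

*Proof.* The products over steps in (5.2) agree on the two sides. A pair of selections $\mathsf r^+,\mathsf r^-$ for $\pi^+,\pi^-$ defines a selection $\mathsf r$ for $\pi$, if we forget the links that $\mathsf r^-$ selects in $c$ and $c'$. Each $\mathsf r$ arises $n_{cc}n_{c'c'}$ times. It remains to compare the corresponding summands.

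In each of the six factors $K$, delete the pairs that have a point in a noncentral cell. Then put the selected links of the noncentral cells back into the matching. These are $O(\lambda^5)$ operations. By Lemma 5.1 they extract the factors $p_\tau(x-y)$ of the deleted pairs, with total relative error $O(\lambda^5\epsilon)$.

The remaining factors $K$ for $\pi$ are exactly the products of those for $\pi^+$ and $\pi^-$, because the two central parts are too far apart to interact.

The extracted factors also agree, except for the pairs with a point in $c$ or $c'$. Each of these contributes $(1+o(1))p$. Both sides have four of them in the numerator. In the denominator, $X_{\pi^+}X_{\pi^-}$ has four and $X_\pi$ has two. ∎

*Proof of Proposition 5.1.* We use (5.3), the independence of $\pi^+$ and $\pi^-$, and Lemma 5.5:

$$G(\mathbf 1_c,\mathbf 1_{c'})\ge\tfrac12\big\langle\mathsf EX_{\pi^+}+\mathsf EX_{\pi^-}\big\rangle\ge\Big\langle\sqrt{\mathsf E(X_{\pi^+}X_{\pi^-})}\Big\rangle\ge\frac{1-o(1)}p\Big\langle\sqrt{n_{cc}\,n_{c'c'}\,Y}\Big\rangle.$$

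By Lemma 5.4 and (4.11), all but a fraction $o(1)$ of the pairs $c,c'\in\mathcal D'$ therefore satisfy

$$G(\mathbf 1_c,\mathbf 1_{c'})\ge(1-5\theta-o(1))\,\ell^6\sqrt{\rho_c\rho_{c'}}.$$

The other pairs give nonnegative values. For $f=\sum_{c\in\mathcal D'}\sqrt{\rho_c}\,\mathbf 1_c$ we conclude that $G(f,f)\ge(1-5\theta-o(1))\|f\|_2^4$.

By (1.4), $\|f-\phi^{\rm GP}\|_2^2\le C\theta N$ for large $N$, with $C$ independent of $\theta$. Inserting $f/\|f\|_2$ into (5.1) gives $\langle\phi,\gamma_N\phi\rangle\ge N_0-C\sqrt\theta N$ for large $N$. Since $\theta$ was arbitrary, the proposition follows. ∎

### 5.4 The thermal cloud and the final estimate

We no longer assume $N_0\gtrsim N$. Let $\Theta=\mathbf 1(h_0\ge1/\xi)$ and $\gamma_{\rm th}=\gamma_{N,0}-N_0|\varphi_0\rangle\langle\varphi_0|$. Let $\gamma^{\rm gc}$ be the density matrix of the grand canonical ideal gas (Appendix A).

By (2.1) and (A.2), $F-F_0^{\rm gc}\lesssim N\xi^{-2}$. Since $v\ge0$ and $\|\gamma^{\rm gc}\Theta\|\le\xi$, inequality (A.6) gives

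$$\big\|\big(\sqrt{\gamma_N}-\sqrt{\gamma^{\rm gc}}\big)\Theta\big\|_2^2\lesssim N/\xi.$$

Hence $\|\Theta(\gamma_N-\gamma^{\rm gc})\Theta\|_1\lesssim N\xi^{-1/2}$. In $\gamma^{\rm gc}$, the levels $0<n\omega<1/\xi$ carry at most $\sum_nCn^2/(n\omega)\lesssim N\xi^{-2}$ particles. With (A.2) we obtain

$$\|\Theta\gamma_N\Theta-\gamma_{\rm th}\|_1=o(N),\qquad\|\Theta\gamma_N\Theta\|=o(N),\qquad\operatorname{Tr}(1-\Theta)\gamma_N=N_0+o(N).\tag{5.5}$$

For every projection $Q$ we have $\|Q\gamma_N\|_1\le(N\operatorname{Tr}Q\gamma_N)^{1/2}$. If $N_0=o(N)$, then (1.2) follows from this and (5.5).

Otherwise we may assume $N_0\gtrsim N$. The function $\phi$ of Proposition 5.1 satisfies $\|\Theta\phi\|_2^2\le\xi\langle\phi,h\phi\rangle\lesssim1/\xi$. Let $\psi$ be the normalization of $(1-\Theta)\phi$, so that $\|\psi-\phi\|_2\to0$. Put $Q=1-\Theta-|\psi\rangle\langle\psi|$. Proposition 5.1 and (5.5) imply

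$$\langle\psi,\gamma_N\psi\rangle=N_0+o(N),\qquad\operatorname{Tr}Q\gamma_N=o(N).$$

All blocks of $\gamma_N$ that involve $Q$ are thus $o(N)$ in trace norm. So is the rank-one block $\Theta\gamma_N|\psi\rangle\langle\psi|$, because

$$\|\Theta\gamma_N\psi\|_2\le\big(N\|\Theta\gamma_N\Theta\|\big)^{1/2}=o(N).$$

This proves (1.2). Finally, (5.5) gives $\|\gamma_{\rm th}\|=o(N)$, so (1.3) follows as well. Together with (A.1), this establishes Theorem 1.1. ∎

## A Some properties of the ideal Bose gas

We keep $\beta=1$ and $N\omega^3\sim1$. Let $F_0^{\rm gc}$ and $\gamma^{\rm gc}$ be the free energy and density matrix of the grand canonical ideal gas with mean particle number $N$. From [DSY, Section 1.5, Proposition A.1, Corollaries A.1 and A.2] we use that $N_0$ is nondecreasing in $N$ and that

$$N_0=[N-\zeta(3)\omega^{-3}]_++o(N),\tag{A.1}$$

$$0\le F_0-F_0^{\rm gc}\lesssim\ln N,\qquad\|\gamma_{N,0}-\gamma^{\rm gc}\|_1=o(N).\tag{A.2}$$

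The oscillator spectrum gives

$$(k\omega)^{-3}\le\operatorname{Tr}e^{-kh_0}=(1-e^{-k\omega})^{-3}\le1+C(k\omega)^{-3}.\tag{A.3}$$

Since $h_0\varphi_0=0$, the ratio $Z^0_{N-k}/Z^0_N$ is the probability that $\varphi_0$ holds at least $k$ particles. Hence $Z_n^0$ is nondecreasing in $n$, and

$$\sum_{k=1}^NZ^0_{N-k}/Z^0_N=N_0.\tag{A.4}$$

Let $\operatorname{Li}_j(z)=\sum_kz^kk^{-j}$, and let $z$ maximize $N\ln z-\omega^{-3}\operatorname{Li}_4(z)$ over $(0,1]$. We have

$$F_0^{\rm gc}=\sup_{0<z'<1}\Big(N\ln z'-\sum_kk^{-1}z'^k\operatorname{Tr}e^{-kh_0}\Big).$$

Thus (A.1)–(A.3) imply

$$F_0\le N\ln z-\omega^{-3}\operatorname{Li}_4(z)+C\ln N,\qquad\omega^{-3}\operatorname{Li}_3(z)=N-N_0+o(N).\tag{A.5}$$

Finally, let $\Gamma$ be an $N$-particle state with one-particle density matrix $\gamma$. Denote by $(x_i,\psi_i)$ and $(y_j,\varphi_j)$ the eigenvalues and eigenfunctions of $\gamma$ and $\gamma^{\rm gc}$. The relative entropy estimates in [DSY, Section 4.2 and the proof of Lemma 4.1] state that

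$$\operatorname{Tr}h_0\gamma-S(\Gamma)-F_0^{\rm gc}\gtrsim\sum_{i,j}|\langle\psi_i,\varphi_j\rangle|^2\frac{(x_i-y_j)^2}{(x_i+y_j)(1+y_j)}.$$

Since $(x-y)^2/(x+y)\ge(\sqrt x-\sqrt y)^2$, we conclude that, in the Hilbert–Schmidt norm,

$$\big\|\big(\sqrt\gamma-\sqrt{\gamma^{\rm gc}}\big)(1+\gamma^{\rm gc})^{-1/2}\big\|_2^2\lesssim\operatorname{Tr}h_0\gamma-S(\Gamma)-F_0^{\rm gc}.\tag{A.6}$$
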